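# The algebraic K-theory of modular group algebras and of truncated polynomial algebras in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute all K-groups of the group algebra of every finite abelian group over every finite field. More generally, we compute the relative K-groups of $k[x_1,\dots,x_d]/(x_1^{a_1},\dots,x_d^{a_d})$ for arbitrary exponents and any perfect field $k$ of characteristic $p$. For an arbitrary finite group $G$, we identify the $p$-part of $K_*(\mathbb F_qG)$ with the ordinary homology of an explicit mapping cone built from centralizers. We deduce that the K-groups grow polynomially, with degree equal to the $p$-rank of $G$, and we compute $K_*(\mathbb F_2Q_8)$.

## 1. Introduction

Throughout, $k$ is a perfect field of characteristic $p$. We write $W=W(k)$ and $W_l=W/p^l$, and $F$ is the Frobenius of $W$.

### Previous results

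Let $k$ and $G$ be finite and let $n\ge1$. Then $K_n(kG)$ is finite. Its prime-to-$p$ part is $K_n(kG/\mathrm{rad})$, which is known from Quillen's calculation for finite fields. The problem is to find the $p$-part. Apart from work in degrees 1 and 2, such as [Mag], the best results are these.

- Hesselholt and Madsen [HM2] computed $K_*(k[x]/(x^a),(x))$. This covers cyclic groups. Speirs [Sp] gave a second proof.
- Angeltveit, Gerhardt, Hill and Lindenstrauss [AGHL] treated several variables when $p$ divides none of the exponents. In the remaining cases, which include all abelian $p$-group algebras, they obtained a spectral sequence.
- Lück, Reich, Rognes and Varisco [LRRV] expressed $\mathrm{TC}(kG)$ as a homotopy colimit of the spectra $\mathrm{TC}(kC)$ over cyclic subgroups. The resulting spectral sequence does not collapse in general.
- Vogeli [V] treated certain groups with Sylow subgroup of order $p$.
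- Moselle [Mo] computed $K_*(kG)$, for finite $k$, when $G$ is elementary abelian and when $G$ is $\mathrm{SL}_2$, $\mathrm{PSL}_2$, $\mathrm{GL}_2$ or $\mathrm{PGL}_2$ of $\mathbb F_{p^r}$.

To my knowledge, the K-groups were not known in all degrees for any $p$-group that is neither cyclic nor elementary abelian.

### New results

**Theorem A.** *Let $G$ be a finite abelian $p$-group. Let $G_s$ be its subgroup of $p^s$-th powers, and let $r_s$ be the rank of $G_s$. Define integers $\mu_{n,s}$ by*
$$\sum_n\mu_{n,s}z^n=\frac{(|G_s|-|G_{s+1}|)\,z}{(1-z)^{r_s-1}(1-z^2)^2}.$$
*Then there is an isomorphism of abelian groups*
$$K_n(kG)\cong K_n(k)\oplus\bigoplus_{l\ge1}W_l^{\,\mu_{n,l-1}-\mu_{n,l}}.$$

This settles all finite abelian groups, because the group algebra of the prime-to-$p$ part is a product of finite extensions of $k$. For elementary abelian groups it recovers Moselle's series. For $\mathbb F_2[C_4\times C_2]$ and $i\ge1$, the 2-parts of $K_{2i-1}$ and $K_{2i}$ are $(\mathbb Z/4)^i\oplus(\mathbb Z/2)^{3i^2+2i}$ and $(\mathbb Z/2)^{3i(i+1)}$.

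Theorem A is a special case of the next result, which completes the calculation begun in [AGHL].

**Theorem B.** *Let $A=k[x_1,\dots,x_d]/(x_1^{a_1},\dots,x_d^{a_d})$, with maximal ideal $\mathfrak m$. Write $a_j=p^{e_j}a_j'$ with $p\nmid a'_j$. For $s\ge0$ and $u\in\{s,s+1\}$, put*
$$f_j(s,u)=\begin{cases}\dfrac{a_j/p^u}{1-z}&\text{if }e_j>s,\\[2ex] 1+\dfrac{1+z}{1-z^{2p^{u-e_j}}}\displaystyle\sum_{m=1}^{a_j'-1}z^{2\lfloor p^um/a_j\rfloor}&\text{if }e_j\le s.\end{cases}$$
*Define $\mu_{n,s}$ by*
$$\sum_n\mu_{n,s}z^n=\frac{z}{(1+z)(1-z^2)}\Big(\prod_jf_j(s,s)-\prod_jf_j(s,s+1)\Big).$$
*Then $K_n(A,\mathfrak m)\cong\bigoplus_{l\ge1}W_l^{\,\mu_{n,l-1}-\mu_{n,l}}$.*

Now let $G$ be any finite group. For $g\in G$, define compact Lie groups
$$\Lambda_g=\frac{C_G(g)\times\mathbb R}{\langle(g,-1)\rangle},\qquad \Lambda'_g=\frac{C_G(g)\times\mathbb R}{\langle(g^p,-1)\rangle}.$$
Define homomorphisms $\mathrm{pr}:\Lambda'_g\to\Lambda_g$ and $\psi:\Lambda'_g\to\Lambda_{g^p}$ by $\mathrm{pr}[c,x]=[c,px]$ and $\psi[c,x]=[c,x]$.

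**Theorem C.** *For $k$ and $G$ finite and $n\ge1$,*
$$K_n(kG)_{(p)}\cong H_{n+1}\,\mathrm{Cone}\Big(\bigoplus_{[g]}C_*(B\Lambda'_g;W)\xrightarrow{\ \mathrm{pr}-F\otimes\psi\ }\bigoplus_{[g]}C_*(B\Lambda_g;W)\Big).$$
*The sums run over conjugacy classes, and $\Lambda_{g^p}$ is identified by conjugation with the group of the chosen representative.*

For $k=\mathbb F_p$, the right side is the $\mathbb Z_p$-homology of a finite graph of one-dimensional compact Lie groups. Theorem C is a reduction to ordinary homology, and I do not claim a closed formula for every nonabelian group. It does give the following two results.

**Theorem D.** *Let $k$ be finite and let $G$ be a finite group of $p$-rank $r\ge1$. Put $d_n=\dim_{\mathbb F_p}K_n(kG)/p$. There are constants $c,C>0$ such that $cn^r\le d_n+d_{n-1}\le Cn^r$ for all large $n$.*

**Theorem E.** *For $i\ge1$, we have $K_{2i}(\mathbb F_2Q_8)=0$ and*
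$$K_{2i-1}(\mathbb F_2Q_8)\cong\mathbb Z/(2^i-1)\oplus(\mathbb Z/8)^{\lfloor i/2\rfloor}\oplus(\mathbb Z/4)^{i-2\lfloor i/2\rfloor}\oplus(\mathbb Z/2)^{\lfloor5i/2\rfloor}.$$

### Method

The key idea comes from Gerhardt [G]. She computes the representation-graded groups $\mathrm{TR}^n_\alpha(\mathbb F_p)$ as iterated pullbacks of homotopy fixed point groups over Tate groups. The terms depend only on dimensions, and the gluing map at each stage is determined by linearity over the Bökstedt class.

Her terms are cyclic. In Theorem B they have higher rank, and we do not determine the gluing matrices. Instead we prove that they satisfy a transversality condition, and that this condition alone determines the pullback. For Theorem C we use her cyclic zigzag with direct sums in place of products. This computes a universal example, from which the general case follows.

## 2. Standard inputs

Let $\mathbb T$ be the circle group and let $T=\mathrm{THH}(k)$. We use the following published results.

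**(I1)** Relative K-theory and relative TC agree for nilpotent ideals [DGM]. For a finite-dimensional $k$-algebra, $p$-adic K-theory and TC agree in nonnegative degrees [HM1]. In particular, $K_n(kG)_{(p)}\cong\mathrm{TC}_n(kG)$ for $k,G$ finite and $n\ge1$. Also $\mathrm{TC}_{-1}(\mathbb F_p)=\mathbb Z_p$.

**(I2)** For a connective $p$-complete cyclotomic spectrum $Y$,
$$\mathrm{TC}(Y)=\mathrm{fib}(\mathrm{can}-\varphi:Y^{h\mathbb T}\to Y^{t\mathbb T}),$$
and the fiber of $\mathrm{can}$ is $\Sigma Y_{h\mathbb T}$ [NS]. The functor $\mathrm{TC}/p$ preserves all colimits of connective cyclotomic spectra [CMM, Theorem 2.7].

**(I3)** Put $R=T^{h\mathbb T}$ and $R'=T^{t\mathbb T}$. Then
$$R_*=W[t,\sigma]/(t\sigma-p),\qquad R'_*=W[t^{\pm1}],\qquad |t|=-2,\quad|\sigma|=2.$$
The map $\mathrm{can}$ inverts $t$. The map $\varphi$ is $F$-semilinear, with $\varphi(t)=pt$ and $\varphi(\sigma)=t^{-1}$. There is an equivariant $E_\infty$-map $\mathbb Z\to T$, with trivial action on $\mathbb Z$. Every equivariant $T$-module $Y$ satisfies $Y^{h\mathbb T}/t\simeq Y$. See [NS, §IV.4] and [BMS, §6].

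**(I4)** There is a cyclotomic equivalence $\mathrm{THH}(kG)\simeq T\otimes LBG_+$. The Frobenius on the second factor comes from the map $\psi$ that traverses a loop $p$ times [NS, §IV.3].

**(I5)** There is a cyclotomic equivalence $\mathrm{THH}(k[x]/(x^a))\simeq\bigoplus_{m\ge0}T\otimes B_a(m)$. The $B_a(m)$ are finite pointed $\mathbb T$-complexes, with $B_a(0)=S^0$. The Frobenius comes from homeomorphisms $\psi:B_a(m)\to B_a(pm)^{C_p}$. For $m>0$:

- if $a\nmid m$, then $B_a(m)\simeq S^\lambda\wedge(\mathbb T/C_m)_+$, where $\lambda$ is a complex representation of dimension $\lceil m/a\rceil-1$;
- if $a\mid m$, then the reduced integral homology of $B_a(m)$ is $\mathbb Z/a$, in degree $2m/a-1$.

See [HM2, Sp]. Since THH is symmetric monoidal, smash products of these spaces give the analogous decomposition in several variables.

For a finite pointed $\mathbb T$-complex $X$, write
$$N(X)=(T\otimes X)^{h\mathbb T},\qquad P(X)=(T\otimes X)^{t\mathbb T}.$$
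For homogeneous $c\in R_*$, let $R/c$ be the cofiber of $c:\Sigma^{|c|}R\to R$.

**Lemma 2.1.**

1. *$N(X\wedge X')\simeq N(X)\otimes_RN(X')$ and $P(X)\simeq N(X)[t^{-1}]$.*
2. *$N((\mathbb T/C_m)_+)\simeq\Sigma R/(mt)$.*
3. *For $m>0$, $N(B_a(m))\simeq\Sigma^{2\lceil m/a\rceil-1}R/c$, where $c=mt$ if $a\nmid m$, and $c=a$ if $a\mid m$.*
4. *Let $\psi:X\to(X')^{C_p}$ be a homeomorphism, equivariant for $\mathbb T\cong\mathbb T/C_p$. The associated Frobenius $\varphi:N(X)\to P(X')$ induces an $F$-semilinear isomorphism $\pi_*N(X)[\sigma^{-1}]\cong\pi_*P(X')$.*

*Proof.* A circle action on a $\mathbb Z$-module spectrum with only one homotopy group is trivial, since $B\mathbb T$ is simply connected. Base change along $\mathbb Z\to T$ gives $T\otimes S^\lambda\simeq\Sigma^{2\dim\lambda}T$. It also gives the case $a\mid m$ of (3).

Next, $T\otimes(\mathbb T/C_m)_+$ is the fiber of the Euler class $T\to\Sigma^2T$ of the weight $m$ character. This class is $mt$ up to a unit, which proves (2) and the rest of (3).

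It follows that $T\otimes X$ lies in the thick subcategory of equivariant $T$-modules generated by $T$. Hence $P(X)\simeq N(X)[t^{-1}]$, and $(Y\otimes X)^{h\mathbb T}\simeq Y^{h\mathbb T}\otimes_RN(X)$ for every equivariant $T$-module $Y$. This proves (1).

For (4) we follow [Sp]. The Frobenius factors as
$$T\otimes X\to T^{tC_p}\otimes X\to(T\otimes X')^{tC_p}.$$
The second map is an equivalence, because $X$ is finite and $X'/\psi X$ is built from finitely many free $C_p$-cells. Taking homotopy fixed points gives $P(X')\simeq R'\otimes_{\varphi,R}N(X)$. Finally, $\varphi$ identifies $R_*[\sigma^{-1}]$ with $R'_*$. ∎

## 3. Splitting an iterated pullback

Consider a zigzag of $W$-modules and linear maps
$$N_0\xrightarrow{\varphi}P_1\xleftarrow{\mathrm{can}}N_1\xrightarrow{\varphi}P_2\xleftarrow{\mathrm{can}}N_2\to\cdots.$$
Its iterated pullbacks are $H_0=N_0$ and $H_{s+1}=H_s\times_{P_{s+1}}N_{s+1}$.

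**Lemma 3.1.** *Suppose there are positive integers $\ell_1,\ell_2,\dots$ and decompositions $N_s=L_s\oplus U_s$, with $U_0=0$, satisfying the following conditions.*

- *(a) $L_s$ is free of finite rank $\rho_s$ over $W_{\ell_{s+1}}$. For $s\ge1$, both $U_s$ and $P_s$ are finite free over $W_{\ell_s}$, and $\operatorname{rk}P_s=\operatorname{rk}U_s+\rho_s$.*
- *(b) $\varphi|_{L_s}$ is split injective, and $\varphi(U_s)\subset pP_{s+1}$.*
- *(c) $P_{s+1}=\varphi(L_s)+\mathrm{can}(U_{s+1})$.*

*Then the difference maps $H_s\oplus N_{s+1}\to P_{s+1}$ are surjective, the sequence $\rho_s$ is nonincreasing, and*
$$H_s\cong L_s\oplus\bigoplus_{l=1}^sW_{\ell_l}^{\,\rho_{l-1}-\rho_l}.$$

*Proof.* We construct the isomorphism by induction, so that its first component is the projection $H_s\to N_s\to L_s$. The case $s=0$ is trivial.

Write $H_s=\tilde L\oplus B$ for the decomposition at stage $s$, where $\tilde L\cong L_s$. By (b), the map $\tilde L\to P_{s+1}$ agrees with $\varphi|_{L_s}$ modulo $p$. It is therefore a split injection of free $W_{\ell_{s+1}}$-modules. Its cokernel $C$ is free of rank $\operatorname{rk}P_{s+1}-\rho_s$.

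By (c) and Nakayama's lemma, $U_{s+1}\to C$ is surjective. This proves surjectivity of the difference map. The surjection $U_{s+1}\to C$ splits, and by (a) its kernel $Z$ is free of rank $\rho_s-\rho_{s+1}$ over $W_{\ell_{s+1}}$.

Solving the pullback equation for the $\tilde L$-coordinate gives
$$H_{s+1}\cong\ker(B\oplus L_{s+1}\oplus U_{s+1}\to C)\cong B\oplus L_{s+1}\oplus Z.$$
Both isomorphisms respect the projection to $L_{s+1}$. ∎

## 4. Proofs of Theorems A and B

### Step 1. Reduction to a zigzag

For $m\in\mathbb N^d$, put $B(m)=\bigwedge_jB_{a_j}(m_j)$. Then $\mathrm{THH}(A,\mathfrak m)=\bigoplus_{m\ne0}T\otimes B(m)$. The connectivity of the summands tends to infinity. So the sum is also a product, and both $(-)^{h\mathbb T}$ and $(-)^{t\mathbb T}$ commute with it.

Call $m$ *primitive* if some $m_j$ is prime to $p$. By (I1) and (I2), $K(A,\mathfrak m)$ is the product, over primitive $m$, of the spectra
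$$\mathrm{TC}(m)=\mathrm{fib}\Big(\mathrm{can}-\varphi:\prod_{s\ge0}\mathcal N_s\to\prod_{s\ge0}\mathcal P_s\Big),$$
where $\mathcal N_s=N(B(p^sm))$ and $\mathcal P_s=P(B(p^sm))$.

Fix a primitive $m$. Let $S=\{j:m_j>0\}$ and $\xi_{s,j}=p^sm_j/a_j$. By Lemma 2.1, $\mathcal N_s$ is the tensor product over $R$ of the modules
$$\mathcal N_{s,j}=\Sigma^{2\lceil\xi_{s,j}\rceil-1}R/c_{s,j}\quad(j\in S),\qquad c_{s,j}=\begin{cases}p^sm_jt&\xi_{s,j}\notin\mathbb Z,\\ a_j&\xi_{s,j}\in\mathbb Z.\end{cases}$$
Since $R_*$ is a domain, $\pi_*\mathcal N_{s,j}$ is generated by the class $b_{s,j}$ of the map $\Sigma^{2\lceil\xi_{s,j}\rceil-1}R\to\mathcal N_{s,j}$.

Put
$$e=e(m)=\min\{e_j:j\in S,\ a_j'\mid m_j\},\qquad\min\emptyset=\infty.$$
If $e=0$, then for every $s$ some $c_{s,j}$ is a unit, so $\mathrm{TC}(m)=0$. Assume $e\ge1$ from now on.

### Step 2. Bases

Choose $j_0$ with $p\nmid m_{j_0}$. If $e<\infty$, also choose $j_1$ attaining the minimum that defines $e$. Set
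$$(j(s),c_s)=\begin{cases}(j_0,\ p^st)&s<e,\\(j_1,\ p^e)&s\ge e.\end{cases}$$
We claim that $c_{s,j(s)}$ is a unit multiple of $c_s$, and that $c_s$ divides every $c_{s,j}$.

If $\xi_{s,j}$ is an integer, then $a_j'\mid m_j$, so $e_j\ge e$. Suppose $s<e$. Then $\xi_{s,j_0}$ is not an integer, since that would force $e\le e_{j_0}\le s$. Also $p^st$ divides $p^{s+1}=p^st\sigma$, and hence divides $a_j$ whenever $\xi_{s,j}$ is an integer. Now suppose $s\ge e$. Then $\xi_{s,j_1}$ is an integer, and $p^e$ divides both kinds of $c_{s,j}$. This proves the claim.

Multiplication by $c_s$ on $R/c_s$ is null as an $R$-module map. Indeed, it vanishes on the generator, and the remaining obstruction lies in an odd homotopy group of $R/c_s$, which is zero. Consequently, for $j\neq j(s)$,
$$R/c_s\otimes_RR/c_{s,j}\simeq R/c_s\otimes_R\big(R\oplus\Sigma^{|c_{s,j}|+1}R\big),$$
compatibly with the maps from $R/c_s$.

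Apply these splittings one after another. We find that $\pi_*\mathcal N_s$ is free over $R_*/c_s$ on classes $y_{s,I}$, indexed by subsets $I\subset S\setminus\{j(s)\}$. Their degrees are
$$\delta_s(I)=\sum_{j\in I}2\lfloor\xi_{s,j}\rfloor+\sum_{j\in S\setminus I}\big(2\lceil\xi_{s,j}\rceil-1\big).\tag{1}$$

For $J\subset S$, let $V_s^J\subset\pi_*\mathcal N_s$ be the image of $\pi_*\bigotimes_{j\in J}\mathcal N_{s,j}$ under external multiplication by $\prod_{j\in S\setminus J}b_{s,j}$. The splittings are compatible with the maps from $R/c_s$, so
$$V_s^J=\mathrm{span}_{R_*}\{y_{s,I}:I\subset J\setminus\{j(s)\}\}\qquad\text{whenever }j(s)\in J.\tag{2}$$

Put $\ell_s=\min(s,e)$. By Lemma 2.1, $\mathcal P_0=0$. The same lemma shows that $\pi_*\mathcal P_{s+1}$ has two bases over $W_{\ell_{s+1}}[t^{\pm1}]$: the classes $\varphi(y_{s,I})$ and the classes $\mathrm{can}(y_{s+1,I'})$.

### Step 3. Transversality

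**Lemma 4.1.** *The class $\varphi(y_{s,I})$ lies in the $R'_*$-span of those $\mathrm{can}(y_{s+1,I'})$ with $\delta_{s+1}(I')\ge\delta_s(I)-1$.*

*Proof.* Each $\varphi(b_{s,j})$ is an $R'_*$-multiple of $\mathrm{can}(b_{s+1,j})$, because the latter generates $\pi_*\mathcal N_{s+1,j}[t^{-1}]$. Both $\varphi$ and $\mathrm{can}$ respect external products. Hence $\varphi(V_s^J)\subset R'_*\cdot\mathrm{can}(V_{s+1}^J)$ for every $J$.

Take $J=I\cup\{j(s),j(s+1)\}$. By (2), only sets $I'\subset I\cup\{j(s)\}$ occur in $\varphi(y_{s,I})$.

Now compare the sums (1) term by term, writing $\xi=\xi_{s,j}>0$. The $j$-th term of $\delta_{s+1}(I')$ is either $2\lfloor p\xi\rfloor$ or $2\lceil p\xi\rceil-1$. Both are at least $2\lfloor\xi\rfloor$. So the terms with $j\in I$ do not decrease, and the term with $j=j(s)$ decreases by at most 1. Every other $j$ lies in neither $I$ nor $I'$, and then $2\lceil p\xi\rceil-1\ge2\lceil\xi\rceil-1$. ∎

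### Step 4. The pullback

Fix $n$, and put $N_s=\pi_n\mathcal N_s$ and $P_s=\pi_n\mathcal P_s$. Twist their $W$-module structures by $F^s$. Then $\varphi$ and $\mathrm{can}$ are both linear. Only sets $I$ with $\delta_s(I)\equiv n\pmod2$ contribute.

Let $L_s\subset N_s$ be spanned by the degree $n$ classes $\sigma^ay_{s,I}$ with $a\ge0$, so that $\delta_s(I)\le n$. Let $U_s$ be spanned by the degree $n$ classes $t^ay_{s,I}$ with $a\ge1$, so that $\delta_s(I)>n$. We check the hypotheses of Lemma 3.1.

- The ring $R_*/c_s$ is $W_{\ell_{s+1}}$ in each nonnegative even degree and $W_{\ell_s}$ in each negative even degree. This gives $U_0=0$ and (a).
- We have $\varphi(\sigma^ay)=t^{-a}\varphi(y)$ and $\varphi(t^ay)=p^at^a\varphi(y)$. This gives (b).
- The module $P_{s+1}$ is spanned by $\varphi(L_s)$ and the classes $t^a\varphi(y_{s,I})$ with $\delta_s(I)\ge n+2$. By Lemma 4.1, the latter involve only sets $I'$ with $\delta_{s+1}(I')>n$. So they lie in $\mathrm{can}(U_{s+1})$. This gives (c).

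Since $\mathcal P_0=0$, the spectrum $\mathrm{TC}(m)$ is the limit over $s$ of the homotopy pullbacks $\mathcal N_0\times_{\mathcal P_1}\cdots\times_{\mathcal P_s}\mathcal N_s$. The surjectivity in Lemma 3.1 holds in every degree. By induction, the Mayer–Vietoris sequences therefore identify $\pi_n$ of these pullbacks with $H_s$.

For fixed $n$ and large $s$, we have $L_s=0$, and $\mathrm{can}:N_s\to P_s$ is bijective. So the tower stabilizes in each degree, and
$$\pi_n\mathrm{TC}(m)\cong\bigoplus_{l\ge1}W_{\min(l,e)}^{\,\rho_{l-1}-\rho_l},\qquad\rho_s=\#\{I:\delta_s(I)\le n,\ \delta_s(I)\equiv n\bmod2\}.$$
Thus the number of summands of length greater than $s$ is $\rho_s$ if $s<e(m)$, and is zero otherwise.

### Step 5. Counting

Put $h(0)=1$, and $h(\xi)=z^{2\lfloor\xi\rfloor}+z^{2\lceil\xi\rceil-1}$ for $\xi>0$. For $s<e(m)$ the number $\xi_{s,j_0}$ is not an integer. So (1) gives
$$\sum_n\rho_s(n)z^n=\frac{\sum_Iz^{\delta_s(I)}}{1-z^2}=\frac{z}{(1+z)(1-z^2)}\prod_{j=1}^dh(p^sm_j/a_j).$$
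We must sum this over primitive $m$ with $e(m)>s$.

The condition $e(m)>s$ says that each $m_j$ lies in a set $D_j$. Here $D_j=\mathbb N$ if $e_j>s$, and $D_j=\{0\}\cup\{v:a_j'\nmid v\}$ otherwise. We have $v\in D_j$ if and only if $pv\in D_j$. The sum over primitive $m$ is therefore the sum over $\prod D_j$ minus the sum over $p\prod D_j$.

It remains to check that $\sum_{v\in D_j}h(p^uv/a_j)=f_j(s,u)$ for $u\in\{s,s+1\}$. If $e_j>s$, then $b=a_j/p^u$ is an integer, and
$$\sum_{v\ge0}h(v/b)=1+\frac{z+z^2}{1-z^2}+(b-1)\frac{1+z}{1-z^2}=\frac b{1-z}.$$
If $e_j\le s$, sum the geometric series in each nonzero residue class modulo $a_j'$. This proves Theorem B.

For Theorem A, write $G=\prod_j\mathbb Z/p^{e_j}$. Then $kG\cong A$ with $a_j=p^{e_j}$. Now $f_j(s,u)=1$ when $e_j\le s$, so $\prod_jf_j(s,u)=|G_u|/(1-z)^{r_s}$. Substitution gives the stated series. ∎

## 5. Proof of Theorem C

Let $M$ be the monoid, under composition, of the maps $\mathbb T\to\mathbb T$ of the form $\zeta\mapsto a\zeta^{p^s}$, with $a\in\mathbb T$ and $s\ge0$. This is the $p$-typical version of McCandless's Witt monoid [Mc].

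A right $M$-space $X$ has a $\mathbb T$-action and an equivariant map $\psi:p^*X\to X$. Here $p^*X$ denotes $X$ with $a\in\mathbb T$ acting through $a^p$. Free loop spaces are examples.

The map $\psi$ is a Frobenius lift, and $X\mapsto T\otimes X_+$ is a colimit-preserving functor to cyclotomic spectra [Mc; Mo, §2]. The $p$-th power map of $\mathbb T$ induces a natural map $\mathrm{pr}:(p^*X)_{h\mathbb T}\to X_{h\mathbb T}$. Define
$$\Phi(X)=\mathrm{TC}(T\otimes X_+),$$
$$\Psi(X)=\mathrm{cofib}\big(\mathrm{pr}-F\otimes\psi:\ C_*((p^*X)_{h\mathbb T};W)\to C_*(X_{h\mathbb T};W)\big)^\wedge_p.$$

**Theorem 5.1.** *There is a natural equivalence $\Sigma\Phi(X)\simeq\Psi(X)$.*

*Proof.* Both are colimit-preserving functors from right $M$-spaces to $p$-complete spectra. For $\Phi$ this is (I2).

Right $M$-spaces form the presheaf ∞-category on the one-object category with endomorphisms $M$. A colimit-preserving functor is therefore determined by its value on the free object $M$, together with the left $M$-action on that value.

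The monoid $\pi_0M\cong\mathbb N$ is generated by the map $\theta(\zeta)=\zeta^p$. We will show that $\Sigma\Phi(M)$ and $\Psi(M)$ are both $W$, concentrated in degree zero, with $\theta$ acting as $F^{-1}$. This suffices, because spectra concentrated in degree zero form an ordinary category.

Write $M=\coprod_{s\ge0}M_s$, according to the degree $p^s$. As a right $\mathbb T$-space, $M_s=\mathbb T/C_{p^s}$. The map $\psi:p^*M_s\to M_{s+1}$ is a homeomorphism. Left multiplication by $\theta$ also sends $M_s$ to $M_{s+1}$.

**The value $\Psi(M)$.** The map $F\otimes\psi$ takes the $s$-th summand of the source equivalently onto the $(s+1)$-st summand of the target. The map $\mathrm{pr}$ preserves $s$. By triangularity, the cofiber is $C_*((M_0)_{h\mathbb T};W)\simeq W$.

Write $w[s]$ for the class of $w\in W$ in the $s$-th component. The relations are $w[s]=F(w)[s+1]$. Hence $\theta(w[0])=w[1]=F^{-1}(w)[0]$.

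**Reduction of $\Phi(M)$ to direct sums.** Put $Y=T\otimes M_+$, $\mathcal N_s=N(M_{s+})$ and $\mathcal P_s=P(M_{s+})$. Let $Z$ and $Z'$ be the cofibers of $\bigoplus\mathcal N_s\to Y^{h\mathbb T}$ and $\bigoplus\mathcal P_s\to Y^{t\mathbb T}$.

Homotopy orbits commute with sums, so $\mathrm{can}:Z\to Z'$ is an equivalence. By (I3), $Z/t=0$, so $t$ acts invertibly on $Z$. As in [CMM, §2], we now use that $\varphi(t)$ is divisible by $p$. Every element of $\pi_*(Z/p)$ has the form $t^2x$, and
$$\varphi(t^2x)=p^2t^2\varphi(x)=0.$$
Thus $\mathrm{can}-\varphi:Z/p\to Z'/p$ is an equivalence. It follows that $\Sigma\Phi(M)$ is the $p$-completion of the cofiber of
$$\mathrm{can}-\varphi:\bigoplus_s\mathcal N_s\to\bigoplus_s\mathcal P_s.\tag{3}$$

**The value $\Phi(M)$.** By Lemma 2.1, $\mathcal N_s=\Sigma R/(p^st)$. All homotopy groups in (3) lie in odd degrees, and $\pi_n\mathcal P_s=W_s$ for odd $n$.

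For odd $n\ge1$, the map $\varphi:\pi_n\mathcal N_s\to\pi_n\mathcal P_{s+1}$ is bijective. Since $\mathcal P_0=0$, triangularity shows that (3) is bijective on $\pi_n$.

For $n=1-2a$ with $a\ge1$, the map $\mathrm{can}$ is bijective. Up to a unit, $\varphi\,\mathrm{can}^{-1}$ is $p^aF:W_s\to W_{s+1}$. These are Gerhardt's gluing maps in negative dimensions [G, Theorem 1.1]. So (3) is injective on $\pi_n$, with cokernel
$$\operatorname{colim}_s\,(W_s,\ p^aF)\cong\begin{cases}W[1/p]/W&a=1,\\0&a\ge2.\end{cases}$$
The cofiber of (3) is therefore $\Sigma^{-1}(W[1/p]/W)$. Its $p$-completion is $W$, in degree zero.

**The action of $\theta$.** Let $C_k$ be the colimit for $a=1$. Its terms are obtained from those for $\mathbb F_p$ by applying $W\otimes_{\mathbb Z_p}-$. Under this identification, $\varphi$ becomes $F\otimes\varphi$ and $\theta$ becomes $1\otimes\theta$.

Applying $F^{-s}\otimes1$ to the $s$-th term identifies $C_k$ with $W\otimes C_{\mathbb F_p}$. Since $\theta$ raises $s$ by one, it acts as $F^{-1}\otimes u$. Here $u\in\mathbb Z_p$ is its action on $C_{\mathbb F_p}\cong\mathbb Q_p/\mathbb Z_p$.

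To find $u$, take $k=\mathbb F_p$. The one-point $M$-space is the homotopy colimit of $M$ under its left action. Hence $\mathrm{TC}_{-1}(\mathbb F_p)=\mathbb Z_p/(u-1)$. By (I1), this forces $u=1$. ∎

Now take $X=LBG$, the classifying space of principal $G$-bundles over $\mathbb R/\mathbb Z$. Then $X_{h\mathbb T}$ is the classifying space of the topological groupoid of these bundles and their isomorphisms covering rotations.

The bundle with monodromy $g$ is $(\mathbb R\times G)/\big((y+1,h)\sim(y,gh)\big)$. Its automorphisms covering rotations are the maps $(y,h)\mapsto(y+x,ch)$ with $c\in C_G(g)$. They form the group $\Lambda_g$. Hence $X_{h\mathbb T}\simeq\coprod_{[g]}B\Lambda_g$, a description familiar from equivariant Tate K-theory [Hu].

Pulling back along $p:B\mathbb T\to B\mathbb T$ replaces $\Lambda_g$ by $\Lambda_g\times_{\mathbb T,p}\mathbb T$. The map $[c,x]\mapsto([c,px],x)$ identifies $\Lambda'_g$ with this group, and gives the stated formula for $\mathrm{pr}$. The map $\psi$ pulls a bundle back along the $p$-fold cover. It sends $[c,x]$ to the automorphism $[c,x]$ of the bundle with monodromy $g^p$.

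The homology groups involved are finitely generated over $W$, so $p$-completion changes nothing. Theorem C now follows from Theorem 5.1, (I1) and (I4). ∎

## 6. Proof of Theorem D

In this section cohomology has coefficients in $\mathbb F_p$. We use Quillen's theorems [Q] for a compact Lie group $\Lambda$:

- $H^*(B\Lambda)$ is a finitely generated algebra whose Krull dimension is the $p$-rank of $\Lambda$.
- If $E$ is a maximal elementary abelian $p$-subgroup, then the kernel $\mathfrak p_E$ of $H^{\rm ev}(B\Lambda)\to H^{\rm ev}(BE)/\sqrt0$ is a minimal prime. Its quotient has dimension $\operatorname{rk}E$.

Put $\alpha_n=\sum_{[g]}\dim H^n(B\Lambda_g')$ and $\beta_n=\sum_{[g]}\dim H^n(B\Lambda_g)$, and let $f=[k:\mathbb F_p]$. For $n\ge2$, the group $\pi_n(\mathrm{TC}(kG)/p)$ has order $p^{d_n+d_{n-1}}$. Reducing Theorem 5.1 modulo $p$ gives
$$f(\alpha_n-\beta_n)\le d_n+d_{n-1}\le f(\alpha_n+\beta_{n+1}).\tag{4}$$

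Let $\tau\in H^2(B\Lambda_g)$ be the Euler class of the rotation character $\Lambda_g\to\mathbb R/\mathbb Z$, whose kernel is $C_G(g)$. Let $Z_g\subset H^*(B\Lambda_g)$ be the annihilator of $\tau$. Writing $\chi$ for Poincaré series, the Gysin sequence gives
$$\chi(BC_G(g))=(1-z^2)\chi(B\Lambda_g)+(z+z^2)\chi(Z_g).$$

The fiber product description of $\Lambda'_g$ makes $B\Lambda_g'$ a circle bundle over $B\Lambda_g\times B\mathbb T$, with Euler class $\tau$ modulo $p$. Its Gysin sequence gives $\chi(B\Lambda'_g)=\chi(BC_G(g))/(1-z^2)$. Hence $\alpha_n=O(n^r)$, and
$$\alpha_n-\beta_n=\sum_{[g]}\sum_{j<n}\dim Z_g^j\ \ge0.\tag{5}$$
The upper bound follows from (4).

For the lower bound, choose an elementary abelian subgroup $E\le G$ of rank $r$. The $p$-th power map of the finite set $C_G(E)$ is not injective, so it is not surjective. Choose $g\in C_G(E)$ outside its image.

Then $E$ is a maximal elementary abelian $p$-subgroup of $\Lambda_g$. A larger one could not lie in $C_G(g)$, by the definition of $r$. It would therefore contain an element $[h,-1/p]$ of order $p$ that centralizes $E$. This means $h\in C_G(E)$ and $h^p=g$, contrary to the choice of $g$.

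So $\mathfrak p_E$ is a minimal prime, and hence is the annihilator of a homogeneous element of $H^{\rm ev}(B\Lambda_g)$. It contains $\tau$, because $E\subset C_G(g)$. Thus $Z_g$ contains a shifted copy of the $r$-dimensional graded ring $H^{\rm ev}(B\Lambda_g)/\mathfrak p_E$. The right side of (5) is therefore at least a positive constant times $n^r$ for large $n$. Now apply (4). ∎

## 7. Proof of Theorem E

The odd part is $K_*(\mathbb F_2)$, so we compute the 2-part. In this section cohomology has coefficients in $\mathbb Z_2$. Write $Q=Q_8\subset SU(2)$ and $\Gamma=Q\cdot U(1)\subset U(2)$.

### The groups and their cohomology

The conjugacy classes of $Q$ are $1$, $-1$, and three classes $\nu$ of elements of order 4. The definitions give the following table.

| $g$ | $\Lambda_g'$ | $\Lambda_g$ | $\mathrm{pr}$ | $\psi$ |
|---|---|---|---|---|
| $1$ | $Q\times U(1)$ | $Q\times U(1)$ | $(q,\zeta)\mapsto(q,\zeta^2)$ | identity |
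| $-1$ | $Q\times U(1)$ | $\Gamma$ | $(q,\zeta)\mapsto q\zeta$ | identity onto $\Lambda_1$ |
| $\nu$ | $\langle\nu\rangle\cdot U(1)$ | $U(1)$ | action on an eigenline of $\nu$ | inclusion in $\Gamma$ |

Recall that $H^*(BQ)$ is concentrated in even degrees. Let $\epsilon$ be the second Chern class of the standard representation. Then $H^{4a}=\mathbb Z/8\{\epsilon^a\}$ for $a>0$, and $H^{4a+2}=\mathbb F_2\{\alpha\epsilon^a,\beta\epsilon^a\}$. Here $\alpha,\beta$ are the Chern classes of two distinct nontrivial characters of $Q/\{\pm1\}=\Gamma/U(1)$. We also have
$$H^*(B(Q\times U(1)))=H^*(BQ)[u],\qquad H^*(B\Lambda'_\nu)=\mathbb Z_2[w,y]/(2y).$$
The classes $w$ and $w+y$ come from the two eigenlines, and $\mathrm{pr}^*$ identifies $H^*(B\Lambda_\nu)$ with $\mathbb Z_2[w]$.

The fiber of $B\Gamma\to BU(2)$ is $S^3/Q$. Its cohomology in degrees $0,1,2,3$ is $\mathbb Z_2,0,\mathbb F_2^2,\mathbb Z_2$. In the Serre spectral sequence, row 3 of $E_\infty$ is torsion-free. It must vanish, because the rational cohomology of $B\Gamma$ is even. So $H^*(B\Gamma)$ is even, and is generated by $1,\alpha,\beta$ over $\mathbb Z_2[c_1,c_2]$.

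Moreover $2(c_1^2-4c_2)=0$ in this ring. Indeed, $c_1^2-4c_2$ is the Pontryagin class of the adjoint $SO(3)$-bundle, which is pulled back from $B(C_2\times C_2)$.

Put $c=w(w+y)$. The restrictions from $B\Gamma$ are as follows.

- To $Q\times U(1)$: $c_1\mapsto2u$ and $c_2\mapsto\epsilon+u^2$.
- To the three groups $\Lambda'_\nu$: $c_1\mapsto2w+y$ and $c_2\mapsto c$ in each, while $\alpha\mapsto(0,y,y)$ and $\beta\mapsto(y,0,y)$.

### Reduction to one map

All the cohomology is even. By Theorem C and universal coefficients, the 2-part of $K_{2i-1}$ is the cokernel of $\mathrm{pr}^*-\psi^*$ in degree $2i$. The 2-part of $K_{2i}$ is its kernel in degree $2i+2$.

The component from $\Lambda_1$ to $\Lambda_1'$ is multiplication by $2^j-1$ on $H^*(BQ)u^j$. It is invertible for $j>0$ and zero for $j=0$. We cancel the invertible part. We also cancel $H^*(BQ)\subset H^*(B\Lambda_1)$ against its copy in $H^*(B\Lambda'_{-1})$, and each $H^*(B\Lambda_\nu)$ against its image.

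Put $D=uH^*(BQ)[u]$ and $Y=y\mathbb F_2[w,y]$. In degree $2i>0$, the kernel is then $\ker\Theta$ and the cokernel is $H^{2i}(BQ)\oplus\operatorname{coker}\Theta$, where
$$\Theta:H^{2i}(B\Gamma)\to D\oplus Y^{\oplus3}$$
is restriction modulo $H^*(BQ)$ and modulo $\mathbb Z_2[w]$. Signs have been absorbed, and all groups below are taken in degree $2i$.

Decompose $Y^{\oplus 3}$ into the diagonal and the triples with sum zero. Also write $Y=Y'\oplus wY'$, where $Y'=y\mathbb F_2[y,c]$. The summand $wY'$ has dimension $\lfloor i/2\rfloor$.

Polynomials in $c_1,c_2$ map into the sum of $D$ and the diagonal. The subgroup of classes $\alpha f_1+\beta f_2$, with $f_1,f_2\in\mathbb Z_2[c_1,c_2]$, projects isomorphically onto the sum-zero triples with entries in $Y'$. This is because $y$ and $c$ are algebraically independent over $\mathbb F_2$.

### The kernel

By the last paragraph, an element of $\ker\Theta$ is a homogeneous polynomial $f(c_1,c_2)$. The coefficient of $u^i$ gives $f(2,1)=0$.

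The class $f(2w+y,c)$ lies in $\mathbb Z_2[w]$. Setting $y=0$ shows that it equals $f(2,1)w^i=0$. Reducing modulo 2 gives $f(y,c)=0$, so $f$ is divisible by 2.

Since $f(2,1)=0$, the polynomial $f/2$ is divisible by $c_1^2-4c_2$. Hence $f=0$ in $H^*(B\Gamma)$. The even K-groups therefore vanish.

### The cokernel

First cancel the classes $\alpha f_1+\beta f_2$ against the sum-zero triples in $Y'$. The sum-zero triples in $wY'$ then split off. So do the multiples of $\alpha$ and $\beta$ in $D$. Together they contribute $(\mathbb Z/2)^{4\lfloor i/2\rfloor}$. What remains is
$$C=\operatorname{coker}\big(\mathbb Z_2[c_1,c_2]\to D'\oplus Y'\oplus wY'\big).$$
Here $D'$ is $\mathbb Z_2[\epsilon,u]/(8\epsilon)$ in degree $2i$, taken modulo $\epsilon^{i/2}$ when $i$ is even.

The group $D'$ has generators $g_b=u^b(\epsilon+u^2)^a$ for $b+2a=i$, with relations $8g_b=8g_{b+2}$. For even $i$ there is one further relation,
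$$\sum_j(-1)^j\binom{i/2}{j}g_{2j}=0.\tag{6}$$

For $b\ge1$, the monomial $c_1^bc_2^a$ maps to $(2^bg_b,\ y^bc^a,\ 0)$. The elements $y^bc^a$ form a basis of $Y'$. These relations therefore eliminate $Y'$ and impose $2^{b+1}g_b=0$. The least positive $b$ is 1 or 2, so every $g_b$ is killed by 8.

If $i$ is odd, the only additional relation is $4g_1=0$. Thus
$$C\cong\mathbb Z/4\oplus(\mathbb Z/8)^{(i-1)/2}\oplus(\mathbb Z/2)^{(i-1)/2}.$$

If $i$ is even, we have $(\mathbb Z/8)^{i/2+1}\oplus wY'$ modulo two more relations. The image of $c_2^{i/2}$ expresses $g_0$ in terms of $wY'$ and the elements $4g_b$ with $b\ge2$. After this substitution, (6) has an odd coefficient on $g_i$, so it eliminates $g_i$. Thus
$$C\cong(\mathbb Z/8)^{i/2-1}\oplus(\mathbb Z/2)^{i/2}.$$

Finally add $(\mathbb Z/2)^{4\lfloor i/2\rfloor}$ and $H^{2i}(BQ)$. The latter is $(\mathbb Z/2)^2$ for odd $i$ and $\mathbb Z/8$ for even $i$. This gives the stated group. ∎
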